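\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{teo}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{quest}[lemma]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\title[Hyperbolic manifolds embed geodesically]{Hyperbolic manifolds of dimension at least three embed geodesically}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every complete finite-volume hyperbolic $n$-manifold with $n\geq 3$, with or without cusps, is a geodesic hypersurface in a complete finite-volume orientable hyperbolic $(n+1)$-manifold. In particular, every hyperbolic link complement embeds geodesically.

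More generally, a geometrically finite hyperbolic manifold of dimension at least three whose cusps have full rank covers a finite-volume one if and only if its holonomy is algebraic.
\end{abstract}

\maketitle

\section*{Introduction}

A complete finite-volume hyperbolic $n$-manifold $M$ \emph{embeds geodesically} if it is a geodesic hypersurface in a connected, orientable, complete finite-volume hyperbolic $(n+1)$-manifold. Martelli \cite{M} raised the following question.

\begin{quest}\label{main:quest}
Which hyperbolic manifolds embed geodesically?
\end{quest}

Only countably many surfaces do. Martelli embedded the $3$-manifolds that are nicely tessellated by right-angled dodecahedra or ideal octahedra. Kolpakov, Reid and Slavich \cite{KRS} embedded the arithmetic manifolds of simplest type, up to a finite cover in odd dimensions, and Kolpakov, Riolo and Slavich \cite{KRiS} embedded many manifolds glued from arithmetic pieces. The last paper records as open both whether some manifold of dimension $n\geq3$ fails to embed, and whether all of them embed virtually. We settle the question.

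\begin{teo}\label{embed:teo}
Every complete finite-volume hyperbolic manifold of dimension $n\geq3$ embeds geodesically.
\end{teo}

The manifold may be cusped, disconnected or non-orientable, and we do not pass to a cover. The theorem follows from a more general one. Call a hyperbolic manifold $\HH^n/\Gamma$ \emph{algebraic} if $\Gamma<\mathrm O^+(n,1)$ is conjugate to a group of matrices with algebraic entries. By local rigidity, finite-volume manifolds of dimension $n\geq 3$ are algebraic \cite{R,GR}, and so are their covers.

\begin{teo}\label{cover:teo}
Let $\HH^n/\Gamma$ be a geometrically finite manifold with $n\geq3$, whose cusps (if any) have rank $n-1$. It covers a finite-volume hyperbolic manifold $W$ if and only if it is algebraic. In that case one may choose $W$ so that a given bounded neighbourhood of the convex core embeds in it.
\end{teo}

For $n=3$, Brooks \cite{B} enlarged geometrically finite groups to lattices after a small deformation. Here the dimension is arbitrary and nothing is deformed.

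The proof goes as follows. We enclose the convex core in a polyhedron, and we write the boundary of this polyhedron as a signed sum of boundaries of compact polytopes. It then suffices to place each polytope in a finite-volume manifold, with matching hypersurfaces. For this we use an arithmetic lattice in $\mathrm O(n,1)\times G'$, where $G'$ collects the Galois conjugates and is not compact. Each point of $G'$ selects a quasi-periodic arrangement of hyperplanes, as in Meyer's cut-and-project method \cite{Me}. The main work is to turn these arrangements into periodic ones. We do this one colour of hyperplanes at a time, by induction on the dimension.

Several ideas are borrowed. The scheme of gluing coloured walls one colour at a time, with weights coming from an invariant measure, is Agol's \cite{A}, and it rests on theorems of Wise \cite{W}. The plan of solving gluing equations approximately by equidistribution and then correcting the error comes from Kahn and Markovic \cite{KM}. Our use of inclusion--exclusion to prescribe correlations goes back to Shearer \cite{S}.

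Section \ref{cells:section} contains the gluing procedure, Section \ref{patterns:section} the periodic approximation, and Section \ref{cusps:section} the treatment of the cusps of the arithmetic lattice. We prove the theorems in Section \ref{proof:section} and add some comments in Section \ref{comments:section}. We write $E^{+r}$ for the closed $r$-neighbourhood of a set $E$.

\section{Cells with labelled walls}\label{cells:section}

\subsection{Walls and cells}
Let $\G$ be a group of isometries of $\HH^m$. A \emph{wall system} is a $\G$-set with finitely many orbits. Each of its elements $s$, called a \emph{wall}, comes equivariantly with:
\begin{itemize}
\item a co-oriented hyperplane $|s|$, on which the stabilizer $\Gamma_s$ acts freely, properly and cocompactly;
\item a colour, which is a positive integer;
\item a locally finite set of \emph{parents}, which are walls of smaller colour whose hyperplanes cross $|s|$.
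\end{itemize}

A \emph{cell} is a convex polyhedron $P$, with a discrete torsion-free group $\Gamma_P<\G$ acting cocompactly on its frontier, and an invariant locally finite set of walls called \emph{labels}. The hyperplanes of the labels meet $P$, miss its interior and cover its frontier. At each point $p\in P$ we require two things. The labels through $p$ have distinct colours. If $s$ is one of them, the parents of $s$ through $p$ are exactly the labels through $p$ of smaller colour.

The \emph{boundary} $\partial P$ is a function of a wall $s$ and a generic point $p\in|s|$. It counts the translates $gP$, with $g\in\G/\Gamma_P$, that contain $p$ and have $s$ as a label. Each is counted with a sign, according to the side of $|s|$ on which it lies.

Some non-compact cells can be coned off, as in \cite{MS,KeM}. Let $Y$ be a convex hyperbolic manifold with smooth compact boundary. The metric outside $Y$ has the form $dt^2+g_t$, and $e^{-2t}g_t$ converges smoothly to a metric $g_\infty$ on $\partial Y$. For large $R$ we may interpolate near $t=R/2$, keeping the curvature below $-1/2$, with
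$$dt^2+4e^{R/2}\sinh^2(t-R/4)\,g_\infty .$$
This is a hyperbolic cone over each component of $(\partial Y,4e^{R/2}g_\infty)$. These components are CAT(1) for large $R$, so the cones are CAT($-1$), see \cite[II.3.14]{BH}. We call a cell \emph{large} if $P/\Gamma_P$ contains $Y^{+R}$ for such $Y$ and $R$, and lies in a bounded neighbourhood of $Y$.

A \emph{cusp cell} is a cell lying between two concentric horoballs, with $\Gamma_P$ a lattice of translations. It becomes large when $\Gamma_P$ is replaced with a deep sublattice.

\subsection{Gluing}
We use two theorems of Wise \cite{W}, see also \cite{AGM}.
\begin{itemize}
\item[(W1)] A hyperbolic group that splits as a finite graph of virtually special groups, with quasiconvex edge groups, is virtually special.
\item[(W2)] Let $H_1,\dots,H_l$ be a malnormal family of quasiconvex subgroups of a virtually special hyperbolic group $G$. There are finite-index subgroups $\dot H_i<H_i$ with the following property. For all finite-index $H_i'\lhd H_i$ contained in $\dot H_i$, there is a finite-index $G'\lhd G$ with $G'\cap H_i=H_i'$ for every $i$.
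\end{itemize}
The second is the usual consequence of the malnormal special quotient theorem: the quotient by the $H'_i$ is residually finite and contains the groups $H_i/H'_i$.

\begin{prop}\label{glue:prop}
Let $P_i$ be finitely many compact or large cells. Suppose that $\sum w_i\,\partial P_i=0$ for some positive integers $w_i$. Then for some $h\geq1$ one can glue $hw_i$ copies of each $P_i/\Gamma_{P_i}$ into a complete hyperbolic manifold without boundary. The holonomy lies in $\G$, and cells are glued along common labels.
\end{prop}

\begin{proof}
Cone off the large cells, so that all components are compact and simply connected. We argue by descending induction on the colour $c$. At stage $c$ we have a compact locally CAT($-1/2$) space, made of cells in the prescribed proportions, whose components have virtually special fundamental groups. Near each boundary point it is a chamber of the arrangement of labels of colour $\leq c$ through that point.

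The boundary facets of colour $c$ fit together into disjoint locally convex faces. Consider a face labelled $s$. By the condition on parents, it finitely covers a \emph{model face}, that is, a component of $|s|/\Gamma_s$ cut along the parents of $s$. Since $\sum w_i\partial P_i=0$, each model face is covered with the same total degree from its two sides.

In each component the face groups form a malnormal quasiconvex family, because the curvature is negative. By (W2) we can pass to a finite cover, of the same degree over all components, in which all the faces over a given model face are isomorphic regular covers of it. There are now equally many of them on the two sides, and we glue them in pairs.

Glued points have the same labels of smaller colour, since these are the parents of $s$. So the new space is locally a chamber for the colours $<c$. Its fundamental groups are virtually special by (W1).

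At the end no boundary is left. Every cone has lifted homeomorphically, and all the cones coming from one large cell occur equally often. We remove them and put the cores back.
\end{proof}

The equation $\sum w_i\partial P_i=0$ has integer coefficients. Every non-negative real solution is therefore a positive combination of non-negative integer solutions.

\section{Patterns}\label{patterns:section}

\subsection{Flats and slots}\label{slots:sub}
Let $K\subset\R$ be a number field with at least two real embeddings. Let $q=-x_0^2+x_1^2+\dots+x_n^2$ and $\G=\mathrm O^+(q,K)$. Let $G'$ be the product of the orthogonal groups of $q$ over the other archimedean completions of $K$. We give $G'$ a left-invariant metric and its Haar measure. The letter $\Lambda$ denotes a torsion-free congruence subgroup of $\G$, acting diagonally on $\HH^n\times G'$.

The form $q$ has $K$-rank one. Reduction theory \cite{Bo} assigns a horoball $O_e(y)$ to each $K$-rational ideal point $e$ and each $y\in G'$, continuously and equivariantly. For fixed $y$ these horoballs are disjoint. The pairs $(x,y)$ with $x$ outside all of them form a set on which $\Lambda$ acts cocompactly. Any compact subset of the quotient misses the horoballs once they are shrunk by a suitable constant.

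A \emph{flat} is a non-empty subspace $V=\mathbf v^\perp\cap\HH^n$, where $\mathbf v$ is a non-empty tuple of independent vectors of $K^{n+1}$ and $q$ is anisotropic on $\mathbf v^\perp$. The tuple is part of the data. A vector that is timelike at a second real place has anisotropic complement. So, by weak approximation, flats are dense among hyperplanes.

A \emph{slot of level $0$} is a flat $V$ with a function $p_V(y)=p(y^{-1}\mathbf v)$ on $G'$, where $p$ is smooth, compactly supported, and takes values in $[0,1]$. The support of $p_V$ is its \emph{window}, and the set $\{p_V=1\}$ is its \emph{core}. The slot has two possible values, \emph{on} and \emph{off}. Their \emph{probabilities} at $y$ are $p_V(y)$ and $1-p_V(y)$.

We always use finitely many orbits of slots. The products of flats with their windows form a locally finite family in $\HH^n\times G'$. By anisotropy, the stabilizer $\Lambda_V$ of $\mathbf v$ acts cocompactly on the corresponding product.

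We work on a \emph{base} $H$. This is either $\HH^n$, with $\Lambda_H=\Lambda$, or the flat of a slot of level $0$, which is then always on. A \emph{slot of positive level} sits on a slot of level $0$, has the same flat, and exists only when the latter is on. We require \emph{separation}: for some $\delta\in(0,1)$, two slots of the same positive level whose windows are within distance $1$ have flats at distance at least $\delta$.

Separation is easy to achieve. Let $v,v'$ be normals to two hyperplanes of $H$ that are flats, and suppose that $v=v'$ or that the hyperplanes are at positive distance. Consider the $\lambda\in\Lambda_H$ for which $\lambda v$ and $v'$ have flats and windows within distance $1$. By local finiteness, $\gen{\lambda v,v'}$ takes finitely many values on them. If $\Lambda$ is deep enough, the only value is $\gen{v,v'}$. If $v=v'$, this makes $\lambda v-v$ isotropic and orthogonal to $v$, hence zero. So the orbits of $v$ and $v'$ can be placed in one level.

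\begin{lemma}\label{filling:lemma}
After shrinking $\Lambda$, there are finitely many levels of hyperplanes of $H$ with the following property. Let $x\in H$, and let $y$ lie in the window of $H$. If $H=\HH^n$, suppose instead that $x$ lies outside the horoballs $O_e(y)$. Then there are finitely many pairs of slots such that:
\begin{itemize}
\item the two slots of a pair have the same level, meet $B(x,1)$, and have $y$ in their cores;
\item for any choice of one slot from each pair, every ray from $x$ in $H$ crosses a chosen slot within distance $1$.
\end{itemize}
\end{lemma}

\begin{proof}
The points $(x,y)$ form a compact set modulo $\Lambda_H$. Choose finitely many pairs of close disjoint hyperplanes, with large cores, that work on a compact set of representatives. Pass to a deep normal congruence subgroup, and use one level for each orbit of pairs.
\end{proof}

We call these the \emph{filling levels} of $H$. We choose filling levels for the flats of the filling slots too, and so on down to points. We put all these flats in level $0$ from the start.

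\subsection{Values and patterns}
Suppose that the levels are $0,\dots,k$. A value of a slot of level $j\geq1$ is either the \emph{blank} or a \emph{state}. The only parent of a blank is the underlying value ``on''.

A state $s$ has a \emph{parent} at every slot of lower level within distance $L_j$ of its flat $|s|$; this parent is a value of that slot. The parents say that the slot underlying $s$ is on, and that the slots underlying the other slots of level $j$ at distance $<\delta$ are off. A state also has a \emph{position} $z_s\colon|s|\to G'$, which we extend to $\HH^n$ by orthogonal projection. Everything is equivariant. There are finitely many orbits of states, and the stabilizer of $s$ is a cocompact lattice on $|s|$.

A \emph{pattern} is a set of values, at most one for each slot, closed under taking parents. The ancestors of a value $a$, including $a$, are required to form a pattern $\gen a$. Patterns are \emph{compatible} if their union is a pattern, and we write $T\cup a$ for $T\cup\gen a$. A pattern is \emph{generated in $E$} if it is generated by values whose flats meet $E$.

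A \emph{chain} is a sequence of values, each a parent of the previous one. Since polygons are thin, a segment joining the first and last flats of a chain of levels $\leq j$ lies within some $C_j=C_j(L_1,\dots,L_j)$ of the union of its flats. We require $L_1\geq1$ and $L_{j+1}\geq L_j+C_j+10$.

\begin{lemma}\label{chain:lemma}
There is a constant $C$, depending only on the $L_j$ and $\delta$, such that the following hold for every convex set $E$.
\begin{enumerate}
\item If two patterns generated in $E$ do not disagree on any slot meeting $E^{+C}$, they are compatible, and their intersection is generated in $E^{+C}$.
\item Let $s$ be a state of level $k$ meeting $E$, and $T$ a compatible pattern generated in $E$. If $b\in T\setminus\gen s$, every segment from $|s|$ to the flat of $b$ meets $E^{+C}$.
\item If a state $s$ meets $E$, each proper ancestor of $s$ that meets $E$ is an ancestor of a parent of $s$ that meets $E^{+C}$.
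\end{enumerate}
\end{lemma}

\begin{proof}
Take two chains whose first flats meet $E$. Suppose that some segment joining their last flats stays far from $E$. The shortest paths from $E$ to its two endpoints then run together for a long time. By the pigeonhole principle, a flat of the first chain and a flat of the second stay boundedly close along a long segment in $E^{+C}$. These two flats are therefore at distance $<\delta$.

For (1), take a slot far from $E$ that has a value in both patterns. Apply the remark to the two chains of states leading to it. Of the two close flats, the one of lower level carries a value in both patterns; if the levels are equal, the slots coincide. The two values agree by hypothesis, and the far slot is an ancestor of this common value.

For (2), take $s$ as one chain and a chain to $b$ as the other. The second avoids $\gen s$, so its flats are at distance $\geq\delta$ from $|s|$.

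For (3), suppose that a chain to the ancestor starts at a parent far from $E$. Take a point of that parent near $|s|$, and join it to a point of the ancestor in $E$. This segment passes within distance $10$ of $|s|$ at a point close to $E$. A flat of the chain near that point is a parent of $s$, by our choice of the $L_j$.
\end{proof}

We write $[E]$ for the set of slots which, if of level $j$, meet $E^{+(k-j)C}$. By (1), the common ancestors of two values on $[E]$ are generated by values on $[E]$.

\subsection{Models}
We think of a pattern as being drawn at random, given a hidden point $y\in G'$. In the next definition $A(T,x)$ is the set of points $y$ that can produce $T$ near $x$, and $f(T)$ is the likelihood of $T$. A deep value is one that imposes no new constraint near $y$.

\begin{defn}
A \emph{model} on $H$ has an \emph{accuracy} $N$ and a \emph{scale} $\tau\leq1/N$. Put $\eta=\tau/N$, and write $\approx$ for equality up to a factor $1\pm1/N$. For $x\in H$ and $T$ generated in $B(x,N)$, the model provides, $\Lambda_H$-equivariantly:
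\begin{itemize}
\item A closed set $A(T,x)\subset G'$, decreasing in $T$. Whether it is empty does not depend on $x$, and $T$ is \emph{legal} if it is not. A point $y$ \emph{fits} $T$ if it lies within $\tau$ of $A(T,x)$.
\item A number $f(T)=f(T;x,y)>0$ for each $y$ that fits $T$.
\item A relation ``the value $a$ is \emph{deep} over $T$ at $(x,y)$''. It depends on $T$ only through $T\cap\gen a$, holds if $a\in T$, persists when $T$ grows, and passes to the ancestors of $a$ that meet $B(x,N)$.
\end{itemize}
The following must hold whenever their terms are defined.
\begin{itemize}
\item[(M1)] In the $2\tau$-ball about any of its points, $A(T,x)$ is convex up to an error $\eta$ in the exponential chart, and it contains a ball of radius $c\tau$. Here $c>0$ depends only on the number of levels. Moving $x$ by at most $N$ moves $A(T,x)$ by at most $\eta$. Moving also $y$ by at most $2\tau$ changes $f(T)$ by a factor $\approx1$.
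\item[(M2)] $f(T\cup T')f(T\cap T')=f(T)f(T')$.
\item[(M3)] Let $y$ fit $T$, and let $a$ be compatible with $T$ and deep over it at $(x,y)$. Then $A(T\cup a,x')$ and $A(T,x')$ coincide in $B(y,2\tau)$, for $x'\in B(x,N)$. In particular $T\cup a$ is legal.
\item[(M4)] Let $y$ fit $T$, and let $U$ be a set of slots meeting $B(x,N)$. Consider the extensions of $T$ by an assignment of values on $U$. The sum of $f$ over the extensions that $y$ fits is $\approx f(T)$. So is the sum over those whose values on $U$ are all deep over $T$.
\item[(M5)] There is an \emph{equidistributed law}, as we now explain.
\end{itemize}
\end{defn}

A \emph{law} is an equivariant family of signed Radon measures $\mu_x$ on pairs $(\omega,y(\cdot))$. Here $\omega$ is a legal assignment on the slots meeting $B(x,N)$. The \emph{field} $y(\cdot)$ is a continuous map $B(x,N)\cap H\to G'$, with oscillation at most $\eta$ and with values within $\eta$ of $A(\omega,x)$. Two of these measures must have exactly the same marginal on the intersection of their balls. If $H=\HH^n$, the marginal of the field alone must be Haar measure on the constant fields.

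A \emph{test function} at $y_0$ is a function $g$ of the field with $|g|\leq1$, which is $\tau^{-1}$-Lipschitz for the uniform distance and vanishes unless $y(x)\in B(y_0,\tau)$. The law is \emph{equidistributed} if
\begin{equation}\label{equi:eqn}
\Big|\mu_x(1_\omega\, g)-\int_{A(\omega,x)}f(\omega;x,y)\,g(y)\,dy\Big|\leq\frac1N f(\omega;x,y_0)\,\mathrm{vol}\,B(y_0,\tau)
\end{equation}
for every assignment $\omega$ on any set of slots meeting the ball, every $y_0$ that fits $\omega$, and every test function $g$ at $y_0$. In the integral, $g$ is evaluated on constant fields. By (M1), every legal assignment then has positive mass when $N$ is large.

A few remarks will be used without mention. Only boundedly many slots of level $0$ meet $B(x,N)$ and have their window near $y$; the others are off with probability one, and we ignore them. A model also has any smaller accuracy. A model on $H$ restricts to a model on a slot $X\subset H$, by requiring that $X$ be on.

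In all our models, the values of level $0$ in $T$ near $x$ have positive probability at every $y$ that fits $T$. Moreover $A(T,x)\subset B(z_s(x),\sigma)$ for each state $s\in T$ near $x$, where $\sigma$ is a radius attached to the level of $s$.

Let $y$ be within $\tau/2$ of $A(T,x)$, and let $Z$ be a slot. Pick $y'\in B(y,\tau/4)$ with a smooth bump density. Then pick a value $a$ of $Z$ that is deep over $T$ at $y'$, with probability proportional to $f(T\cup a)$. We call this a \emph{deep draw}. It does not change $A$ in $B(y,\tau)$. The probability of drawing $a$ is $O(f(T\cup a)/f(T))$, and so is $\tau$ times its Lipschitz constant in $y$.

\begin{lemma}\label{zero:lemma}
Level $0$ alone has models on $\HH^n$ of every accuracy and of every sufficiently small scale.
\end{lemma}

\begin{proof}
Let $\beta$ be small in terms of $N$. Let $\phi\geq0$ be smooth, equal to $2$ on $[0,\beta/2]$ and to $0$ on $[\beta,1]$. Write $p_a(y)$ for the probability of the value $a$, and put
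$$f(T)=\prod_{a\in T}p_a(y),\qquad A(T,x)=\Big\{y:\ \sum_{a\in T}\phi(p_a(y))\leq t\Big\}.$$
Here $t\in(0,1)$ is a regular value of all these sums. Locally there are finitely many sums up to $\Lambda$. So at small scales $A$ is uniformly close to a half-space or to the whole space. Call $a$ deep if $a\in T$ or $p_a(y)\geq2\beta$. Then (M1)--(M4) hold for small $\tau$.

For the law, take a constant field $y$ distributed by Haar measure. Call a value $a$ rare if $p_a(y)<\beta$, and let $\bar a$ be the opposite value. The slots without a rare value get independent values, with their probabilities. On the other slots we use
$$\sum_{J}\ \bigotimes_{a\in J}p_a(y)(\delta_a-\delta_{\bar a})\otimes\bigotimes_{a\notin J}\delta_{\bar a},$$
where $J$ runs over the sets of rare values with $y\in A(J,x)$. These measures are consistent. They give mass $(1+O(\beta))f(\omega)$ to $\omega$ if $y\in A(\omega,x)$, and mass zero otherwise.
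\end{proof}

\subsection{Sampling along a flat or a horosphere}
Suppose that (M1)--(M4) hold on balls much larger than a given $r$. We consider two situations.
\begin{itemize}
\item The set $E$ is the flat of a state $s$ of level $k$, and $T_0=\gen s$. We sample the levels below $k$.
\item The set $E$ is a horoball $O_e(y)$, and $T_0=\emptyset$. We sample all levels.
\end{itemize}
The point $x$ ranges over a bounded neighbourhood of the flat or of the horosphere. Let $y(\cdot)$ be a field defined there, with local oscillation at most $\eta$, and with $y(x)$ within $\eta$ of $A(T_0,x)$. In the second case we suppose that $O_e(y(x))=E$ for all $x$.

\begin{lemma}\label{sample:lemma}
There is a random assignment on the slots meeting $E^{+2r}$, whose distribution depends equivariantly on the data, with the following properties for $x\in E^{+r}$. Its restriction $\omega$ to $B(x,r)$ makes $T_0\cup\omega$ legal, and $y(x)$ is within $O(\eta)$ of $A(T_0\cup\omega,x)$. A given $\omega$ has probability at most
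$$(1+o(1))\,f(T_0\cup\omega)/f(T_0),$$
with equality if $y(x)\in A(T_0\cup\omega,x)$. The term $o(1)$ tends to zero with the errors in (M1), and in (M4) for the sampled slots.
\end{lemma}

\begin{proof}
Let $U$ be the set of slots in $[E^{+2r}]$, of the sampled levels, that have no value in $T_0$. The \emph{foot} of a slot is the nearest point of $E$ in the first case, and the point of its flat nearest to $e$ in the second.

There is $\rho>3r+kC$ such that the ancestors in $U$ of any relevant value of $Z\in U$ meet the $\rho$-ball about the foot of $Z$. In the first case this is Lemma \ref{chain:lemma}(2). In the second, we discard the slots that enter $E$ deeply, since they are always off. A chain to a remote slot of $U$ would have to follow a segment that goes deep into $E$, so there is none.

Let $\pi(Z)$ be the set of slots of $U$ of lower level that meet this ball. Let $U_x$ be the smallest $\pi$-closed set containing the slots of $U$ that meet $B(x,\rho)$. It has bounded size.

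We assign values level by level, in a uniformly random order within each level. When we reach $Z$, let $T_Z$ be generated by $T_0$ and the values on $\pi(Z)$. A value $a$ is \emph{allowed} if, for every $x$ with $Z\in U_x$, the pattern generated by $T_0$ and the values assigned in $U_x$ stays legal, with $y(x)$ within $\eta_1$ of its set $A$. Here $\eta_1$ is a generic number in $[9\eta,10\eta]$. We choose an allowed value with probability proportional to $f(T_Z\cup a)/f(T_Z)$.

By Lemma \ref{chain:lemma}(1), the pattern $\gen a$ meets the values already assigned only inside $T_Z$. So (M3) shows that all values deep over $T_Z$ are allowed. By (M4), the normalizing factor is then $1+o(1)$ whatever happened before, and $a$ is deep with probability $1-o(1)$.

By (M2) the ratios telescope over $U_x$, which gives the upper bound for assignments on $U_x$. Now take an assignment on $U_x$ whose set $A$ contains $y(x)$. By (M3), each of its values is allowed when its turn comes, provided that the boundedly many neighbouring slots outside $U_x$ have received deep values. This gives the lower bound. We pass from $U_x$ to $B(x,r)$ by (M4).
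\end{proof}

\subsection{Adding a level}
A \emph{periodic law} on a flat $X$ is an equidistributed law of the following form. We take finitely many cocompact lattices $\Pi<\Lambda_X$ on $X$. Each has a positive weight, an invariant assignment on the slots meeting $X^{+N}$, and an equivariant field $\hat z\colon X\to G'$. The law is the weighted sum of the Dirac masses at their translates by $\Lambda_X/\Pi$.

Suppose that we have a model on $H$ with levels $<k$, accuracy $N'$ and scale $\tau'$. We add a level $k$ of hyperplanes of $H$, in one of two ways.
\begin{itemize}
\item \emph{Dense case.} We are given a periodic law of accuracy $N'$ on each new slot, equivariantly.
\item \emph{Sparse case.} We are given finitely many orbits of states $s$. For $x\in|s|$, the position $z_s$ oscillates by at most $\tau'/N'$ on $B(x,N')$, and the proper ancestors of $s$ meeting this ball are deep over $\emptyset$ at $(x,z_s(x))$.
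\end{itemize}

\begin{prop}\label{level:prop}
For every $N$ there is an $N'$ such that the model extends to level $k$ with accuracy $N$. The new radius is $\sigma\leq\tau'/N$, and $A$ and $f$ are unchanged on old patterns. In the dense case a legal pattern has at most one blank of level $k$. The number $N'$ and the ratio of the two scales do not depend on the given states or periodic laws.
\end{prop}

\begin{proof}
We choose the following quantities in order, each very large in terms of $C$, $N$ and the previous ones:
$$r',\quad r,\quad 1/\beta,\quad 1/\theta,\quad \sigma/\tau,\quad \sigma/\eps,\quad R,\quad \tau'/\sigma,\quad N'.$$
The new scale is $\tau$. We first establish (M1)--(M4) on balls of radius $r$. We write $o(1)$ for quantities that can be made arbitrarily small once $r$ and $\beta$ are fixed. The errors of the old model, and the errors $O(\tau'^2)$ of exponential charts, are negligible at the scale $\eps$, and we suppress them.

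Put $\kappa=c/100$. Let $\chi_0$ be a symmetric smooth bump of integral one on $G'$, supported in $B(1,\kappa\sigma/4)$. Put $\chi=\chi_0+\theta\max\chi_0$.

\smallskip\noindent\emph{Step 1: the states.}
In the dense case, a new state consists of a translate of one of the periodic assignments and a point $\xi$ in a very fine net of the support of $\chi_0$. Its parents are the assigned values within $L_k$ of its flat, and its position is $\hat z\xi$. Its weight $\nu(s)$ is the given weight times a discretization of $\chi_0(\xi)\,d\xi$.

A chain from a parent to a slot near the flat follows a segment near the flat. Along this segment we can pass from each member of the chain to a later one inside a bounded ball, where the assignment is a pattern. So the ancestors near the flat carry their assigned values, and $\gen s$ is a pattern by Lemma \ref{chain:lemma}(1).

In the sparse case we give all states a tiny weight $\nu(s)>0$, chosen last.

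\smallskip\noindent\emph{Step 2: the sets $A$.}
Let $S$ be a set of new states of a pattern $T$, and let $0\leq D\leq R$. We define $T(S,x,D)$ as the old pattern generated by:
\begin{itemize}
\item the old ancestors of $S$ that meet $B(x,D)$;
\item the old values of $T$ that meet $B(x,10r+4(k-j)r)$, where $j$ is their level.
\end{itemize}
A pattern without new states is legal if its old part is. In general we require
\begin{equation}\label{legal:eqn}
\begin{gathered}
d\big(z_s(x),z_{s'}(x)\big)\leq1.1\,\sigma,\\
d\big(z_s(x),A(T(S,x,D),x)\big)\leq\min(\eps D,\,3|S|\sigma)+\kappa\sigma.
\end{gathered}
\end{equation}
This must hold for every non-empty $S$, all $s,s'\in S$, all $D\leq R$, and all $x\in H$ within $r$ of every flat of $S$. In the dense case we also allow at most one new blank.

Legality passes to subpatterns, and each $\gen s$ is legal. By separation, $|S|$ is bounded in terms of $r$. For a legal $T$ whose set of new states is $S_T$, put
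$$A(T,x)=\bigcap_{s\in S_T}B(z_s(x),\sigma)\ \cap\ \bigcap_{D\leq R}A(T(S_T,x,D),x)^{+\eps D}.$$
Thus a distant constraint is felt gradually as one approaches it.

We check (M1) for $A$ when $S_T\neq\emptyset$. The set is convex. By Jung's theorem the circumcentre $z$ of the points $z_s(x)$ is within $0.8\sigma$ of all of them. It lies in their convex hull, so by \eqref{legal:eqn} it is within $\kappa\sigma$ of each of the remaining sets in the intersection.

These remaining sets all contain $A(T(S_T,x,R),x)$, which passes within $O(\sigma)$ of $z$. By the old (M1) they contain a common ball of radius $c\tau'$ within $3\tau'$ of $z$. Moving from $z$ towards this ball by at most $\sigma/10$, we find a ball of radius $\kappa\sigma$ in $A(T,x)$. By convexity we get the required ball at the scale $\tau$.

If $x$ is moved by $O(r)$, the patterns $T(S_T,x,D)$ change only up to a shift of $D$ by $O(r)$. The constraints with $D\geq R/2$ are vacuous by \eqref{legal:eqn}. So $A(T,x)$ moves by $O(\eps r)$.

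\smallskip\noindent\emph{Step 3: the numbers $f$.}
Put
$$w(s)=(1-\beta)\,\nu(s)\,\frac{\chi(z_s(x)^{-1}y)}{\int_{A(\gen s,x)}\chi(z_s(x)^{-1}y')\,dy'},\qquad
f(T)=b^{l}f(\omega)\prod_{s\in S_T}\frac{w(s)}{f(\omega\cap\gen s)}.$$
Here $l$ is the number of new blanks, and $b=\beta$ in the dense case, $b=1$ in the sparse case. The pattern $\omega$ is generated by the old values of $T$ that meet $B(x,r+C)$.

By Lemma \ref{chain:lemma}(1) and the old (M2), enlarging $\omega$ inside $T$ does not change $f(T)$. So we may compute the four terms of (M2) with the traces of a single $\omega$, and (M2) follows. The rest of (M1) holds because $\chi$ is positive and $\tau,\eps$ are small.

\smallskip\noindent\emph{Step 4: deep values.}
Old values keep their notion of depth. A new state $a\notin T$ is deep over $T$ at $(x,y)$ if $d(z_a(x),y)\leq\kappa\sigma/2$ and all its proper ancestors meeting $B(x,2R)$ are deep over $T$. A new blank outside $T$ is deep only in the sparse case, when its parent is.

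We prove (M3) at a point $(x_0,y)$. By Lemma \ref{chain:lemma}(1), the pattern $T\cap\gen a$ is generated in $B(x_0,r+C)$. Take $S,x,D$ as in \eqref{legal:eqn} for $T\cup a$, and put $S_0=S\cap T$.

Suppose first that $S_0\neq\emptyset$. The pattern $(T\cup a)(S,x,D)$ is obtained from $T(S_0,x,D)$ by adding some ancestors $a'\notin T$ of $a$. We claim that $T\cap\gen{a'}\subset T(S_0,x,D)$ for each of them.
\begin{itemize}
\item If $a\in S$, then $d(x,x_0)\leq3r$ by Lemma \ref{chain:lemma}(2). So all of $T\cap\gen a$ is contained in $T(S_0,x,D)$.
\item Otherwise $a'$ meets $B(x,\rho)$, where $\rho$ is the radius used for its level. Lemma \ref{chain:lemma}(2) gives $d(x,x_0)\leq\rho+2r$. So $T\cap\gen{a'}$ is generated by values of lower level that meet $B(x,\rho+4r)$.
\end{itemize}
This proves the claim. The added values are therefore deep over $T(S_0,x,D)$, and $y$ fits this pattern by \eqref{legal:eqn}. By the old (M3), the old set $A$ does not change in $B(y,2\tau')$.

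Hence the second inequality in \eqref{legal:eqn} persists for $s\in S_0$. For $s=a$, the first inequality holds because $z_a$ is close to $y$. The bound $3|S|\sigma$ then follows from the bound for a state of $S_0$, by the triangle inequality. When $\eps D\leq 3|S|\sigma$, the bound $\eps D$ follows because $y$ fits $T$ and $T(S_0,x,D)\subset T(S_T,x_0,D+O(r))$.

Suppose now that $S=\{a\}$. If $(T\cup a)(S,x,D)\subset\gen a$, we use the legality of $\gen a$. Otherwise $d(x,x_0)=O(r)$ by Lemma \ref{chain:lemma}(2). The pattern is then contained in an extension of $T(S_T,x_0,O(r))$ by deep values. So its set $A$ passes within $\tau+O(\eps r)$ of $y$, and \eqref{legal:eqn} holds.

Thus $T\cup a$ is legal. The comparison above, applied to the full set of new states, shows that $A$ is unchanged in $B(y,2\tau)$.

\smallskip\noindent\emph{Step 5: proof of (M4).}
It is enough to treat one slot. Indeed we can then iterate, and we can bound the weight of a non-deep value at any one slot by summing out the others. For an old slot, use (M2), the old (M4) and Step 4. For a sparse slot, the blank carries almost all the weight.

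Let $X$ be a dense slot that is on. We show that its states contribute $(1-\beta+o(1))f(T)$, and that all but $o(1)$ of this comes from deep states. Group the states $a$ according to their parents $\omega_0$ meeting $B(x,r+2C)$. By (M2) and Lemma \ref{chain:lemma},
$$f(T\cup a)=f(T\cup\omega_0)\,w(a)/f(\omega_0).$$
We know (M4) for old slots. So we must show that $\sum w(a)=(1-\beta+o(1))f(\omega_0)$ over each group.

Subdivide the group according to the parents $\omega$ meeting $B(x,2R+C)$. The periodic law is equidistributed. So the positions $z=z_a(x)$ of the states with parents $\omega$, weighted by $\nu$, have density $f(\omega)\,(1_{A(\omega,x)}*\chi_0)(z)$, up to a negligible error.

By the old (M4) we may keep only the $\omega$ whose values are deep over $\omega_0$. For these, both $A(\omega,x)$ and the old constraints in $A(\gen a,x)$ agree near $y$ with $A_0=A(\omega_0,x)$. Therefore
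$$\sum w(a)=(1-\beta)f(\omega_0)\Big(\int\chi(z^{-1}y)\,\frac{(1_{A_0}*\chi_0)(z)}{(1_{A_0\cap B(z,\sigma)}*\chi)(z)}\,dz+o(1)\Big),$$
where we integrate over $d(z,y)\leq\sigma+\tau$.

The fraction is at most $1$. As $\theta\to0$, it tends to $1$ wherever the numerator is positive. For $y\in A_0$, the numerator is positive almost everywhere on the support of $\chi_0(z^{-1}y)$. So the integral is $1+o(1)$, uniformly by (M1), and almost all of it comes from $d(z,y)\leq\kappa\sigma/2$.

Finally, apply the old (M4) to the old values of $T$ near $x$. It shows that the $\omega$ whose values are deep over $T$ carry all but $o(1)$ of the total weight. By Lemma \ref{chain:lemma}(3), the corresponding states are deep.

\smallskip\noindent\emph{Step 6: a consistent law with too many blanks.}
Let $S$ be a legal set of new states meeting a ball $B(x,N)$. We define a measure $\rho_S$ on the field and the old values on $B(x,r')$. It will be consistent as $x$ varies among such centres.
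\begin{itemize}
\item For $S=\emptyset$, take the old law.
\item If $|S|\geq2$, the possible centres $x$ lie within $N+O(C)$ of a point $x_S$, by Lemma \ref{chain:lemma}(2). Choose $x_S$ equivariantly. Take constant fields and assignments $\omega$ on $B(x_S,2r')$, with density $f(S\cup\omega;x_S,y)$ on $A(S\cup\omega,x_S)$.
\item If $S=\{s\}$, take a random field along $|s|$ as described next. Apply Lemma \ref{sample:lemma} to it, and multiply by $(1-\beta)\nu(s)$.
\end{itemize}

In the chart centred at $z_s(x)$ and rescaled by $\sigma$, the set $A(\gen s,x)$ is a convex body in a compact family. The optimal transport map from the unit ball to the normalized density $\chi1_A$ depends continuously on $A$ in $L^2$, see \cite[Corollary 5.23]{V}. After a small mollification it depends continuously on $A$ in the uniform norm, and it still takes values in $A$. Evaluate it at one random point, the same for all $x$. We get a field whose local oscillation is $o(\tau)$, and whose value at $x$ has a distribution as close as we like to the normalized $w(s)1_A$.

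Put $\rho_S=0$ for illegal $S$. In all cases, $\rho_S$ satisfies \eqref{equi:eqn} for the patterns $S\cup\omega$, with $o(1)$ in place of $1/N$. To the event that $S$ is exactly the set of new states meeting $B(x,N)$, we assign the measure
$$\sum_{S'\supset S}(-1)^{|S'\setminus S|}\rho_{S'}.$$
The sum is over the sets $S'$ of states meeting this ball. This family is exactly consistent, and its old marginal is the old law.

By Step 5, each blank slot contributes a factor $1-(1-\beta+o(1))$ in the dense case, and $1-o(1)$ in the sparse case. So \eqref{equi:eqn} holds with error $o(1)$, if we allow several blanks. This finishes the sparse case.

\smallskip\noindent\emph{Step 7: removing double blanks.}
Go through the pairs $\{X_1,X_2\}$ of new slots meeting $B(x,N)$, in a uniformly random order. If both slots are blank, let $x'$ be the midpoint of their common perpendicular. Make independent deep draws $a_1,a_2$ for them at $(x',y(x'))$, over the old values on $[B(x',3N)]$. Then replace the two blanks with the signed combination
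$$(a_1,\text{blank})+(\text{blank},a_2)-(a_1,a_2).$$
At the end, keep only the values meeting $B(x,N)$. At most one blank survives.

The operation does not affect a function that ignores $X_1$ or ignores $X_2$. Arguing backwards from the last pair, we see that the marginal on a smaller convex set involves only the pairs meeting that set. So the new family is exactly consistent.

The drawn states agree with the old values on $B(x,N+C)$. By Lemma \ref{chain:lemma}(1) they are compatible with each other and with the values that we keep. By (M3) the result is legal, and the field stays close to its set $A$.

An assignment with $l\leq1$ blanks receives corrections only from assignments with at least $l+1$ blanks. Sum these over the auxiliary old values by (M4), and use (M2) and the bounds on deep draws. The corrections change \eqref{equi:eqn} by a relative error $O(\beta)$. This proves (M5).
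\end{proof}

\subsection{Closing up a flat}

\begin{prop}\label{periodic:prop}
For every $N$ there is an $N'$ such that a model of accuracy $N'$ on a flat $X$ has a periodic law of accuracy $N$, at the same scale $\tau$.
\end{prop}

\begin{proof}
We argue by induction on $\dim X$. If $X$ is a point, we replace the densities $f1_A$ with fine atomic measures.

Otherwise, we add the filling levels of $X$ one at a time as dense levels, with all their ranges $L_j$ greater than $N+2$. The induction hypothesis supplies the periodic laws required by Proposition \ref{level:prop}. The number of levels is fixed in advance. So, if $N'$ is large, the final model is as accurate as we like, and all the new radii are $o(\tau)$. Let $\mu$ be its law.

The states of the filling levels form a wall system on $X$, for the group $\Lambda_X$. Here and below we discard a state if it has a parent wall with the same hyperplane. In a legal assignment the slots of Lemma \ref{filling:lemma} are on, and at least one slot in each pair carries a state. So the states cut $X$ into cells of diameter at most $2$. We label each cell by the states that meet it.

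There are finitely many orbits of cells $P$, and each has a positive mass $\mu(P)$. Take a wall $s$ and a generic point of $|s|$. On each side, the cells labelled $s$ that contain this point have total mass $\mu(s)$. Hence $\sum\mu(P)\,\partial P=0$.

By Proposition \ref{glue:prop} we get a weighted finite family of closed manifolds $X/\Pi$, in which each cell $P$ occurs with total weight $\mu(P)$. A label of a cell determines the old values within distance $N$ of the cell, and adjacent cells share a label. So we obtain a $\Pi$-invariant assignment on the old slots meeting $X^{+N}$.

Choose a point in the set $A$ of each cell. Adjacent choices differ by $o(\tau)$, so local averaging turns them into an equivariant field $\hat z$ with local oscillation $o(\tau)$. The cell containing $x$ and the old values near $x$ have the same joint distribution as under $\mu$. Now apply \eqref{equi:eqn} to $\mu$ and sum out the filling levels by (M4). This gives \eqref{equi:eqn} for the periodic law.
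\end{proof}

\section{Cusps}\label{cusps:section}

By Propositions \ref{level:prop} and \ref{periodic:prop}, we can also add the filling levels of $\HH^n$ to a sufficiently accurate model on $\HH^n$. We now regard the states of all positive levels as walls.

The flats that are on at $y$ miss the horoballs obtained by shrinking the $O_e(y)$ by a fixed constant. A convex set lying between two concentric horospheres has bounded diameter. So each region cut out by the walls either has bounded diameter, or lies between $O_e(y)$ and its shrunken copy for some $e$. The regions of the second kind are only known locally, and we must close them up.

\begin{prop}\label{cusp:prop}
If the model is accurate enough, there are finitely many cusp cells $Q_i$ and weights $w_i>0$ such that
$$\sum_{P\ \mathrm{compact}}\mu(P)\,\partial P+\sum_iw_i\,\partial Q_i=0.$$
\end{prop}

\begin{proof}
There are finitely many orbits of labelled facets, so all the boundaries lie in a finite-dimensional space. Let $b_e(\mu)$ be the contribution of the facets of the regions at the cusps in the orbit of $e$. As before,
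$$\sum\mu(P)\,\partial P+\sum_eb_e(\mu)=0.$$
We fix $e$, drop it from the notation, and show that $b(\mu)$ is a positive combination of boundaries of cusp cells.

Apply Lemma \ref{sample:lemma} to the horoball $O_e(y)$, with a constant field $y$ distributed by Haar measure. We get a positive law $\vartheta$ along the whole horosphere. It is equidistributed, and it has the same field marginal as $\mu$.

Fix a large constant $D$, independent of the accuracy. A \emph{patch} is the part of the labelled cusp region of a legal assignment that lies in a ball of radius $D$, centred near its frontier. A \emph{move} replaces a patch with another that agrees with it outside the concentric ball of radius $D/2$. We ignore null sets of centres. A move turns a cusp region into a cusp region, because convexity and the conditions on labels are local. Let $\V$ be the span of the changes of boundary produced by moves.

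\smallskip\noindent\emph{Step 1: $b(\mu)-b(\vartheta)$ is a small combination of moves.}
Let $U$ be the set of slots in $[O_e(y)^{+t}]$, where $y$ is read at the foot of each slot. We take $t$ uniform in $[1,2]$, so that the distribution of $U$ is Lipschitz in the field.

Given $E\subset\HH^n$, we \emph{redraw} an assignment on $E$ as follows. We keep the pattern generated by the values of the slots of $U$ whose feet lie outside $E$. We fill the other slots $Z\in U$ level by level, by deep draws over the values on $\pi(Z)$. This operation has bounded range, and it preserves local legality by (M3). We take $D$ much larger than this range.

Choose an isometry-invariant random $1$-net in $\HH^n$. Colour it with boundedly many colours, so that points of the same colour are $10D$ apart. Let $E_i$ be the union of the unit balls about the points of colour $\leq i$.

The redrawing on $E_i$ can be obtained from the redrawing on $E_{i-1}$ by repeating only the draws near the points of colour $i$. So the two differ by one move at each such point. The last redrawing depends on the field alone, and therefore it has the same distribution for $\mu$ and for $\vartheta$. Thus $b(\mu)-b(\vartheta)$ is an integral of moves. The coefficients are obtained by applying $\mu-\vartheta$ to products of probabilities of deep draws.

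Apply \eqref{equi:eqn} to both laws, and sum using (M2) and (M4). At each centre, the absolute values of the coefficients of the moves that start or end at a given patch add up to $o(1)$ times the $\vartheta$-mass of that patch. Here $o(1)$ tends to zero as the accuracy grows.

\smallskip\noindent\emph{Step 2: periodic approximation.}
Let $\U=\R^{n-1}$ and $\U'$ be the unipotent groups fixing $e$ in $\mathrm O(n,1)$ and in $G'$. The group $\Lambda$ contains a lattice of $\U\times\U'$. The stabilizer of $e$ acts cocompactly on $\U'\backslash G'$, and $O_e(y)$ depends only on $\U'y$.

So we may take $y=u'y_0$, with $u'\in\U'$ and $y_0$ in a bounded fundamental set. For a small linear map $h\colon\U\to\U'$, replace the constant field with $x\mapsto h(x)u'y_0$, where $h$ is applied to the horospherical coordinate of $x$. Lemma \ref{sample:lemma} gives a law $\vartheta_h$. As $h\to0$ its local probabilities tend to those of $\vartheta$, because the threshold $\eta_1$ is generic.

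Suppose that the graph of $h$ is spanned by lattice vectors $a_1,\dots,a_{n-1}$. The field is then periodic, and we can sample on large tori. So $\vartheta_h$ is a limit of averages of cusp cells.

By the argument of Step 1, the boundary of such a cell is congruent modulo $\V$ to the expected boundary of the fully redrawn cell. The latter is the integral over the torus of a local function of the field. A fully redrawn assignment also fits all nearby fields. Its class modulo $\V$ is therefore unchanged when $h$ is deformed through slowly varying equivariant maps, linear or not.

It follows that the class is additive in each $a_i$, as long as the vectors stay close in direction to a fixed basis of $\U$. To see this, deform two fields so that they agree near the hyperplane spanned by the other vectors, and stack the two slabs.

Write each long vector $\ell e_i\in\U$ as a convex combination of boundedly close lattice vectors. The class and the covolume are both multi-additive. Approximating the coefficients by rationals, we find that $b(\vartheta)$ is congruent modulo $\V$ to a convex combination of vectors $b(\vartheta_h)$, with $h$ periodic and of size $O(1/\ell)$.

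We thus obtain a positive measure $\bar\vartheta$ on cusp cells with two properties. It gives each patch at least half of its $\vartheta$-mass. The difference $b(\bar\vartheta)-b(\vartheta)$ lies in $\V$ and is as small as we like.

\smallskip\noindent\emph{Step 3: correction.}
Now $b(\mu)-b(\bar\vartheta)$ is an integral of moves with the same bound as in Step 1. We reverse the moves that have a negative coefficient.

On each torus, take a random $10D$-separated set of centres, of fixed small intensity. At each centre we perform each available move with the probability dictated by its coefficient. These probabilities add up to $o(1)$, so this is possible.

The result is a finite positive measure on cusp cells whose total boundary is exactly $b(\mu)$. In a finite-dimensional space such an integral is a finite positive combination.
\end{proof}

\section{Proof of the main results}\label{proof:section}

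Let $\HH^n/\Gamma$ be algebraic and as in Theorem \ref{cover:teo}. Since $\Gamma$ is finitely generated, we may suppose that $\Gamma<\G=\mathrm O^+(q,K)$ for a real number field $K$. After adjoining a square root, $K$ has two real embeddings.

Let $Y\subset\HH^n$ be a $\Gamma$-invariant convex set such that $Y/\Gamma$ has finite volume, has smooth compact boundary, and contains the given neighbourhood of the core. We may suppose that the boundary is not empty.

\subsection{From polyhedra to compact polytopes}
Take an invariant locally finite cover of $Y$ by closed sets $B_i$, with some Lebesgue number $\rho>0$. It consists of small balls and of disjoint horoballs $O\subset\mathrm{int}\,Y$ at the cusps. For a finite set $I$ of indices, put $Y_I=Y\cap\bigcap_{i\in I}B_i$. The non-empty $Y_I$ are compact, except for $Y_\emptyset=Y$ and the horoballs.

We use one more cover for each cusp. Let $\Theta$ be the lattice of translations in the stabilizer of $O$. Let $\lambda\in\G$ be a dilation by $2$ at the cusp, so that $\lambda O\subset O$ and $\lambda\Theta\lambda^{-1}=2\Theta$. We cover $O$ by $\lambda O$ and small balls, invariantly under $2\Theta$. We use the same notation $Y_I$, with $O$ in the role of $Y$.

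Let $R$ be large. For each $Y_I$ we choose, equivariantly, a set of outer unit normals whose geodesics reach a $\frac1{10}$-separated and $\frac15$-dense subset of the frontier of $Y_I^{+R}$ at time $R$. Along the horosphere bounding $O$ we make one choice of normals, and no others are used there. We use this choice in both covers, and we transport it to $\lambda O$.

Each chosen vector $v$ defines the half-space that lies behind the hyperplane orthogonal to its geodesic at time $R$. We perturb these hyperplanes slightly and equivariantly, so that they become distinct flats. Let $P_I$ be the intersection of the half-spaces of all the chosen vectors, in the given cover, that are outer normals to $Y_I$. Then
$$Y_I^{+(R-1)}\subset P_I\subset Y_I^{+(R+1)}.$$

Suppose that two hyperplanes of $P_I$ are within distance $L$. Their points of tangency are then at a distance bounded in terms of $L$, so the base points of their vectors are at distance $O_L(e^{-R})$. Call two vectors adjacent if their hyperplanes belong to a common $P_I$ and are within distance $1$. The number of neighbours of a vector is bounded independently of $R$. So we can colour the vectors equivariantly with $k$ colours, with $k$ independent of $R$, starting with the horospheres.

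Fix ranges $L_1,\dots,L_k$ as in Section \ref{patterns:section}. The \emph{node} of a hyperplane of $P_I$ consists of this hyperplane and of all those that can be reached from it by steps of the following kind. From a hyperplane of colour $j$, we pass to a hyperplane of $P_I$ of smaller colour within distance $L_j$.

We now fix $R$ large. The node and the facet of a vector based at $p$ then depend only on $Y_I\cap B(p,\rho)$. We also take $R$ large enough to cone off $P_\emptyset/\Gamma$.

\begin{prop}\label{node:prop}
There is a wall system for $\G$, and an equivariant choice of a wall for each node, with the following properties. Every $P_I$ is a cell. If $P_I$ is compact, then $-\partial P_I$ is a non-negative combination of boundaries of compact cells and cusp cells.
\end{prop}

\begin{proof}
An \emph{item} is a node or a compact $P_I$. Its \emph{members} are the nodes properly contained in it. Its base is its top hyperplane in the first case, and $\HH^n$ in the second.

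Up to our identifications there are finitely many items. They have trivial stabilizers, and each node is a member of finitely many items. We transport all structures along the identifications, which act on $G'$ by conjugation.

\smallskip\noindent\emph{Choice of the slots.}
We treat the polytopes first, and then the nodes by decreasing colour. For an item $\Sigma$ we choose the following.
\begin{itemize}
\item \emph{Its own slots of level $0$.} These are the orbits of the hyperplanes of $\Sigma$, with $1\in G'$ in the interior of their cores, and the flats needed to fill its base. If $\Sigma$ is a node, we take the window of its base inside the cores that the same hyperplane has in the items above $\Sigma$.
\item \emph{A copy of the own slots of each item above it.} In the copy we compose $p$ with an iterate of a fixed smooth non-decreasing function $\psi$, which vanishes below $1/3$, equals $1$ above $2/3$, and satisfies $\psi^{-1}(1/2)=\{1/2\}$. Lower items use higher iterates.
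\item \emph{A group $\Lambda_\Sigma$.} It is contained in the groups of the items above, and it is deep enough for separation.
\item \emph{Sparse levels.} The level $j$ consists of the orbits of the members of colour $j$, and it has range $L_j$.
\item \emph{An accuracy and an initial scale.} For a node these are much larger and much smaller, respectively, than all the accuracies and scales used in the items above it.
\end{itemize}
These choices can be made before any state is known, because the parameters in Section \ref{patterns:section} do not depend on the states.

The \emph{standard assignment} of $\Sigma$ is as follows. A slot of level $0$ is on if and only if $p(1)\geq1/2$. The hyperplane of each member carries the state of that member. All other sparse slots are blank.

\smallskip\noindent\emph{Choice of the states.}
We now treat the nodes by increasing colour. To each we give a state $s$ with two properties:
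\begin{enumerate}
\item In each item above it, $s$ is deep over $\emptyset$ at every $(x,z_s(x))$, with room to spare, and its position varies slowly. So it can be used in the sparse case of Proposition \ref{level:prop}.
\item On a huge ball about the node, the ancestors of $s$ are standard and $z_s$ is extremely close to $1$.
\end{enumerate}

Suppose that the members of an item $\Sigma$ have such states. Lemma \ref{zero:lemma} and Proposition \ref{level:prop} give a model on $\HH^n$ with the sparse levels of $\Sigma$.

By (2) and Lemma \ref{chain:lemma}(3), the ancestors near $\Sigma$ of the members are reached through members only. By the definition of a node, they therefore agree with the standard assignment of $\Sigma$. So this assignment, taken on a large ball, generates a pattern by Lemma \ref{chain:lemma}(1). All its values are deep at $y=1$. By (M3) it is legal, and its set $A$ contains a ball about $1$.

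If $\Sigma$ is a node, restrict the model to its base and apply Proposition \ref{periodic:prop}. By \eqref{equi:eqn}, some translate of one of the periodic assignments is standard on a huge ball, and has its field close to $1$ there. We take it as the state $s$, with its lattice as stabilizer and its field as position. This gives (2).

We view $s$ in an item above $\Sigma$ by forgetting the slots that this item does not use, and by putting blanks on its extra sparse slots. The slots underlying $s$ and its ancestor states are on, by our choice of windows. The ancestor states near any point $x$ have positions within the initial scale of $\Sigma$ of $z_s(x)$. The ancestors of level $0$ near $x$ have positive probability near $z_s(x)$ in $\Sigma$, hence probability at least $1/3$ in the item above. So they are all deep there, and (1) holds.

By (2), the parents of these walls along the facets of any $P_I$ are exactly the hyperplanes of $P_I$ of smaller colour that pass there. So every $P_I$ is a cell.

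\smallskip\noindent\emph{Subtracting a polytope.}
Let $\Sigma$ be a compact $P_I$. Add the filling levels of $\HH^n$ to its model, with colours greater than $k$. By (M4), the standard assignment extends to a legal assignment on all slots near $P_I$. The filling walls of this assignment cut $P_I$ into compact cells of positive mass, whose boundaries add up to $\partial P_I$.

All these cells occur with positive coefficients in the relation of Proposition \ref{cusp:prop}. Hence $-\partial P_I$ is a non-negative combination of boundaries of compact cells and cusp cells.

Finally, we let $\G$ act by replacing each orbit of states with $\G/\Gamma_s$, where $\Gamma_s$ is the stabilizer. We take a single orbit for each node. Relations between boundaries push forward to this wall system.
\end{proof}

\subsection{The two theorems}

\begin{proof}[Proof of Theorem \ref{cover:teo}]
We have already noted that algebraicity is necessary. For the converse, we claim that in each of our covers
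$$\sum_I(-1)^{|I|}\,\partial P_I=0,$$
where the sum is over the orbits of sets $I$ with $Y_I\neq\emptyset$. Indeed, let $v$ be a chosen vector based at $p$. Pick an index $i$ such that $B_i$ contains the $\rho$-ball about $p$ in $Y_\emptyset$. Adding $i$ to $I$, or removing it, changes the sign, but it changes neither the facet nor the node of $v$.

Let $P_O$ be the polyhedron of a horoball $O$, and let $m$ be the index of $\Theta$ in the stabilizer of $O$. In the cover of $O$, the terms for $O$ and for $\lambda O$ contribute $2^{n-1}m\,\partial P_O$ and $-m\,\partial P_O$. So $\partial P_O$ is a linear combination of boundaries of compact polytopes $P_I$. By the relation for the cover of $Y$, the same is true of $\partial P_\emptyset$.

By Proposition \ref{node:prop}, it follows that $-\partial P_\emptyset$ is a non-negative combination of boundaries of compact cells and cusp cells. We make the cusp cells large, and we pass to an integer relation in which $P_\emptyset$ occurs.

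Proposition \ref{glue:prop} now gives a complete hyperbolic manifold, made of finitely many cells of finite volume. One of its components $W$ contains $Y/\Gamma$. Since $Y$ is convex, $\HH^n/\Gamma$ covers $W$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed:teo}]
Suppose first that $M=\HH^n/\Gamma_0$ is connected. We may suppose that $\Gamma_0$ has algebraic entries. Extend its action to $\HH^{n+1}$ so that it preserves the orientation.

We make the cusps of full rank by adding parabolics, a standard device (see \cite{BC}). Put a cusp at infinity in the half-space model, and consider the two vertical hyperplanes parallel to $\HH^n$ at a large algebraic Euclidean distance. The half-spaces beyond them project orthogonally into a small horoball of $\HH^n$. So, if we do this equivariantly at all cusps, all these half-spaces are disjoint.

Remove the half-spaces, divide by $\Gamma_0$, and glue the two hyperplanes at each cusp by the orthogonal translation. We get a complete, orientable, algebraic and geometrically finite $(n+1)$-manifold. Its cusps have full rank, and it contains $M$ in its convex core.

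If $M$ is disconnected, we do this for each component, and we take a Klein combination of algebraic conjugates of the resulting groups.

By Theorem \ref{cover:teo}, a neighbourhood of the convex core embeds in a finite-volume manifold $W$. This neighbourhood is orientable. So it lifts to the orientation cover of $W$, if $W$ is not orientable already.
\end{proof}

\section{Comments}\label{comments:section}

An orientable manifold \emph{bounds geometrically} if it is the geodesic boundary of an orientable complete finite-volume hyperbolic manifold. The consequences drawn in \cite{M} for dodecahedral and octahedral manifolds now hold in general.

\begin{cor}
Let $M$ be an orientable complete finite-volume hyperbolic manifold of dimension $n\geq3$. The union of two copies of $M$ bounds geometrically. If $M$ has a fixed-point free orientation-reversing isometric involution, then $M$ itself bounds geometrically.
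\end{cor}

\begin{proof}
Cut the manifold of Theorem \ref{embed:teo} along $M$. In the second case, close up one copy of $M$ with the involution.
\end{proof}

The proof of Theorem \ref{embed:teo} uses the hypothesis $n\geq3$ only to know that $M$ is algebraic. So a finite-area hyperbolic surface embeds geodesically if and only if it is algebraic, and this completes the answer to Question \ref{main:quest}.

Our construction gives no useful bound on the volume of $W$. It also produces cusps, even when $M$ is closed. Finally, it says little about a single copy of $M$, because all the ends are closed up together. This cannot be avoided in general: Long and Reid \cite{LR} proved that a closed $3$-manifold that is the geodesic boundary of a compact orientable hyperbolic $4$-manifold has integral $\eta$-invariant.

\begin{quest}
Is every obstruction to bounding geometrically a bordism invariant of the manifold together with its holonomy?
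\end{quest}

\end{document}
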